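# The degree of irrationality of K3 surfaces and abelian varieties is unbounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex K3 surface of Picard number one and degree $2d$ has degree of irrationality at least a constant times $d^{1/4}$. This proves a conjecture of Bastianelli, De Poi, Ein, Lazarsfeld and Ullery. We also prove that, in each dimension $g\ge3$, the degree of irrationality of a very general abelian variety grows at least like a power of the degree of its primitive polarization.

## 1. Introduction

The degree of irrationality $\operatorname{irr}(V)$ of a complex projective $n$-fold is the least degree of a dominant rational map $V\dashrightarrow\mathbb P^n$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery conjectured that it is unbounded on very general polarized K3 surfaces and abelian surfaces [BDELU, Conjecture 4.2]. The following was known.

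- **Abelian surfaces.** Here the conjecture is false: Chen [Ch] proved $\operatorname{irr}\le4$. Martin [Ma] proved equality for very general $(1,d)$-polarized surfaces with $d\nmid6$. After work of Moretti [Mo], Huang, Jiang and Yang [HJY] determined the invariant for all abelian surfaces.
- **K3 surfaces.** Stapleton [St] proved $\operatorname{irr}=O(\sqrt d)$ in degree $2d$ and conjectured that this is the true order. The surfaces with $\operatorname{irr}=2$ are understood [BCCD], but the best lower bound was $3$. The survey [CM] calls unboundedness the main open question for K3 surfaces and records no example with $\operatorname{irr}\ge4$.
- **Abelian varieties of dimension $g\ge3$.** The best lower bound for a very general one was $(3g+1)/2$, due to Colombo, Martin, Naranjo and Pirola [CMNP]. They left open whether $\operatorname{irr}$ depends on the degree of the polarization.

**Theorem A.** There is an absolute constant $c_0>0$ such that every K3 surface $S$ with $\operatorname{Pic}(S)=\mathbb ZL$, $L$ ample, satisfies
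$$\operatorname{irr}(S)\ge c_0\,(L^2)^{1/4}\qquad\text{and}\qquad \operatorname{irr}(S)\ge\tfrac1{16}(L^2)^{1/6}.$$
The same bounds hold for the degree of any dominant rational map from $S$ to a surface with $p_g=0$.

**Theorem B.** For each $g\ge3$ there are $c_g,\epsilon_g>0$ such that a very general polarized abelian variety $A$ of type $(1,d_2,\dots,d_g)$ satisfies
$$\operatorname{irr}(A)\ge c_g\,d_g^{\,\epsilon_g}.$$
More precisely, a dominant rational map of smaller degree from $A$ to any $g$-fold is birationally the quotient by a finite group of maps $x\mapsto\pm x+b$.

Call a generically finite dominant map *primitive* if its function field extension has no proper intermediate field. Maps of prime degree are primitive. The next theorem extends Martin's obstruction to maps of degree three. It also shows that the factorization of Chen's maps through an intermediate surface is unavoidable in large degree.

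**Theorem C.** Let $A$ be an abelian surface with $NS(A)=\mathbb ZL$. The degree of any primitive map from $A$ to a surface with $p_g=0$ satisfies the bounds of Theorem A.

We do not reach Stapleton's conjectured exponent $1/2$. The constant $c_0$ is ineffective, because it comes from a theorem of Tessera and Tointon [TT]. The exponent $1/6$ and Theorem B do not use that theorem.

**Method.** We reduce to a primitive map $f$ that kills the transcendental part of $H^2$. Then $f_*L$ is highly divisible, an integrality constraint in the spirit of [Ma]. A multiplicity estimate, as in Ein–Lazarsfeld [EL], shows that the branch divisor is large. On a Galois cover, the Hodge index theorem then forces two sheets that meet along a large divisor to be numerically close. Primitivity makes all sheets close, which is impossible when $\deg f$ is small. Kulikov [Ku] used the Hodge index theorem on fibre products of generic plane covers. We handle arbitrary singularities using $\psi$-classes on moduli spaces of pointed curves.

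**Conventions.** We write $D\preceq D'$ if $D'-D$ is pseudo-effective, and we often omit pullbacks. On a smooth projective $n$-fold let $Q(x,y)=x\cdot y\cdot N_1\cdots N_{n-2}$ with the $N_i$ nef. If $Q(x,x)>0$, the Hodge index theorem says that $|y|^2=-Q(y,y)$ is positive semidefinite on $x^\perp$. Hence, for nef $u,v$ with $Q(u,x),Q(v,x)\ge0$,
$$|u^\perp|^2\le\frac{Q(u,x)^2}{Q(x,x)},\qquad Q(u,v)\le\frac{2\,Q(u,x)\,Q(v,x)}{Q(x,x)},\tag{1.1}$$
where $u^\perp$ is the component of $u$ in $x^\perp$. We also use Siu's inequality [La, Theorem 2.2.15]: for $u,v$ nef and $u$ big,
$$v\preceq n\,\frac{u^{n-1}\cdot v}{u^n}\,u.\tag{1.2}$$
For a primitive permutation group, every invariant graph with an edge is connected, and every nontrivial normal subgroup is transitive.

## 2. The main inequality

In §§2–5, $V$ is a normal $\mathbb Q$-factorial projective variety of dimension $n\ge2$ with $K_V\equiv0$, and $L$ is an ample $\mathbb Q$-divisor. We write $a_E$ for the discrepancy of an exceptional divisor $E$ over $V$. We assume:

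**(H1)** Every Weil divisor on $V$ is numerically an integer multiple of $L$.

**(H2)** There is $\tau\ge1$ such that a general member $D\equiv bL$ of any linear system without fixed components satisfies $\operatorname{ord}_ED\le b\tau a_E$ for all exceptional $E$.

Let $V\dashrightarrow Y$ be primitive of degree $k\ge2$. Choose the model $Y$ smooth and projective, and such that the fibre map $s:Y\to\operatorname{Sym}^kV$ is a morphism. Let $f:W\to Y$ be the normalization of $Y$ in $\mathbb C(V)$. Since $V^k\to\operatorname{Sym}^kV$ is finite, the birational map $\pi:W\to V$ is a morphism.

On a Galois cover of $Y$ that splits $f$, the sum of the $k$ pullbacks of $L$ comes from an ample class on $\operatorname{Sym}^kV$. Thus $f_*L$ is the pullback of that class under the generically finite map $s$. In particular it is nef, big, and compatible with blowing up $Y$. Our last assumption is:

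**(H3)** $f_*L\equiv\nu\gamma$, where $\nu>0$ and $\gamma$ is an integral divisor on $Y$.

**Theorem 2.1.** Put $\Lambda=(\nu-k)/\tau$.

(a) If $n=2$, then $\Lambda\le3600k^3$, and $\Lambda\le C_1k^2$ for an absolute constant $C_1$.

(b) In general, $\Lambda\le k^{C(n)}$, where $C(n)$ depends only on $n$.

Let $R$ be the ramification divisor of the finite map $f$, and put $B=f_*R$. The curve class $\alpha=f_*(L^{n-1})$ is nonnegative on pseudo-effective divisors.

**Lemma 2.2.** We have $K_Y\cdot\alpha\le0$, $\ \gamma\cdot\alpha\ge L^n$, and $B\cdot\alpha\ge\Lambda\,\gamma\cdot\alpha$.

*Proof.* We have
$$f^*K_Y+R=K_W=\pi^*K_V+\sum a_EE,$$
where $E$ runs over the $\pi$-exceptional divisors. Thus $K_W\cdot L^{n-1}=0$, which gives the first assertion. By (H1), $\pi_*f^*\gamma\equiv cL$ for an integer $c\ge1$, which gives the second.

Let $D'$ be a general member of a free linear system on $W$ of class $tf^*\gamma$, with $t>0$. Then $D=\pi_*D'\equiv tcL$, and (H2) gives
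$$\pi^*D-D'\le tc\tau\sum a_EE.$$
Pushing forward to $Y$, we obtain
$$kK_Y+B\succeq\frac{\nu-k/c}{\tau}\,\gamma\succeq\Lambda\gamma.$$
Now intersect with $\alpha$. ∎

## 3. Nef models of the ramification divisor

Call a free and big divisor $H$ on $Y$ *admissible* if every prime divisor $\Gamma$ with $\Gamma\cdot\gamma^{n-1}>0$ has $\Gamma\cdot H^{n-1}>0$.

Let $m$ be the least integer greater than $\sum_{j=1}^n2^{1/j}j$, so $m=5$ when $n=2$. Every subvariety $Z$ meeting the open set where $s$ is quasi-finite has $\gamma^{\dim Z}\cdot Z\ge1$. By the Angehrn–Siu theorem for nef and big divisors [Ko, Theorem 5.9], $|K_Y+m\gamma|$ therefore separates the points of that open set. So, after blowing up $Y$, **the moving part of $|K_Y+m\gamma|$ is admissible**.

Fix any admissible $H$. A prime divisor $\Gamma$ on a generically finite cover of $Y$ is *negligible* if $\Gamma\cdot H^{n-1}=0$.

**Proposition 3.1.** There is a smooth projective variety $X$, with an action of a finite group $G$, and a generically finite Galois morphism $q:X\to Y$ with group $G$, which splits $f$ into sheets $p_1,\dots,p_k:X\to W$. It carries effective divisors $A_i$ and $\delta_{ij}=\delta_{ji}$ $(i\ne j)$, permuted by $G$ as the sheets are, with the following properties. Put $R_i=\sum_{j\ne i}\delta_{ij}$.

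1. $A_i$ is nef, and $A_i-R_i$ is effective.
2. $\delta_{ij}^2=-\delta_{ij}\cdot A_i=-\delta_{ij}\cdot A_j$ as numerical classes of codimension two.
3. If $\Gamma\subset X$ is not negligible and has inertia group $I\subset G$, its coefficient in $\delta_{ij}$ is $\#\{\sigma\in I:\sigma i=j\}$.
4. Up to negligible divisors, $R_i=p_i^*R$, $\ \sum_iR_i=q^*B$, and $A_i\sim R_i+q^*(K_Y+(n+1)H)$.

*Proof.* **Construction.** Choose a surjective morphism $h:Y\to\mathbb P^n$ with $h^*\mathcal O(1)=H$. Let $Z$ be the normalization of $\mathbb P^n$ in $\mathbb C(V)$. Choose general coordinates, so that the branch divisor of $Z\to\mathbb P^n$ contains neither $o=[0:\dots:0:1]$ nor the hyperplane $x_n=0$.

Project from $o$, and put $F=\mathbb C(\mathbb P^{n-1})$ and $\varphi=x_n/x_0$. By Bertini's theorem, $\mathbb C(V)$ is the function field of a smooth, projective, geometrically connected curve $C$ over $F$. Let $\Xi\subset C$ be the set of zeros and poles of $\varphi$. It has $2\deg(Z/\mathbb P^n)\ge4$ geometric points, so $(C,\Xi)$ is stable.

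Let $\Omega$ be a finite Galois extension of $\mathbb C(Y)$ that contains $\mathbb C(V)$ and splits $\Xi$. The embeddings $\mathbb C(V)\to\Omega$ over $\mathbb C(Y)$ are distinct points $z_1,\dots,z_k\in C(\Omega)\setminus\Xi$ with
$$\varphi(z_1)=\dots=\varphi(z_k).$$
The moduli stack of stable pointed curves is proper and has a finite cover by a scheme. So, after enlarging $\Omega$ and applying equivariant resolution, we get a smooth projective equivariant model $X\to Y$ of $\Omega$ over which $(C_\Omega;\Xi,z_1,\dots,z_k)$ extends to a stable family.

Let $\mathcal C_i\to X$ be the stable model of $(C_\Omega;\Xi,z_i)$. Every $z_j$ extends to a section of it. The line bundle $\psi_i=z_i^*\omega_{\mathcal C_i/X}$ is nef, being the pullback of a $\psi$-class [ACG, Chapter XIV, §5]. If $\mathcal C\to X$ is the stable model of $(C_\Omega;\Xi)$, then also $\psi_i=z_i^*\omega_{\mathcal C/X}(\Xi)$ [Kn].

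The value along $z_i$ of the relative differential $d\varphi/\varphi$ is a nonzero rational section of $\psi_i$. Let $A_i$ be its divisor. Let $\delta_{ij}$ be the Cartier divisor on which the sections $z_i,z_j$ of $\mathcal C_i$ agree. It is the pullback, under the moduli map of $(C_\Omega;\Xi,z_i,z_j)$, of the boundary divisor where the last two points collide. Hence it is symmetric in $i,j$. Equivariance follows from the uniqueness of stable models.

**Proof of (2).** On $\delta_{ij}$, the bundle $\mathcal O(\delta_{ij})=z_j^*\mathcal O(z_i)$ agrees with $z_i^*\mathcal O(z_i)=\psi_i^{-1}$. The same holds with $i$ and $j$ exchanged.

**Proof of (1).** Let $\Gamma\subset X$ be a prime divisor, and let $\varpi$ be a uniformizer of $O=\mathcal O_{X,\Gamma}$. Work in the regular local ring of $\mathcal C_i$ at the point $x$ where $z_i$ meets the closed fibre over $O$. This is a smooth point of the fibre, outside $\Xi$. Thus $\varphi=\varpi^au$ with $u$ a unit, and $d\varphi/\varphi=du/u$.

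Let $t$ be a local equation of $z_i$. The function $u-u(z_i)$ vanishes on every $z_j$ through $x$. It is therefore divisible by $t\prod_j(t-t(z_j))$, where the product is over those $j\ne i$. Differentiating at $t=0$ gives
$$\operatorname{ord}_\Gamma A_i\ge\sum_j\operatorname{ord}_\Gamma t(z_j)=\operatorname{ord}_\Gamma R_i.$$

**Proof of (3) and (4).** Let $\Gamma$ be non-negligible, so its image $\Gamma_0\subset\mathbb P^n$ is a divisor. Let $I_i\subset I$ be the stabilizer of $i$. The coefficient of $\Gamma$ in $p_i^*R$ is $|I|-|I_i|$, and its coefficient in $q^*B$ is the sum of these numbers. The ramification divisor of $h\circ f$ is $R+f^*R_h$, with $R_h\sim K_Y+(n+1)H$. It therefore suffices to prove (3), and to show that $A_i$ agrees with $p_i^*(R+f^*R_h)$ along $\Gamma$.

*Case 1: $\Gamma_0$ dominates $\mathbb P^{n-1}$.* Then $F\subset O$, so $\mathcal C_O=C\times_FO$, and $z_i$ specializes to a closed point $y_i\in C$.

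If $y_i\in\Xi$, then $\Gamma_0=\{x_n=0\}$, which is not a branch component. As $d\varphi/\varphi$ generates $\omega_C(\Xi)$ at $y_i$, all the coefficients in question vanish.

Otherwise $(\mathcal C_i)_O=C\times_FO$. The order of $d\varphi/\varphi$ at $y_i$ is the coefficient of the ramification divisor of $h\circ f$, which gives the assertion on $A_i$. The sections $z_i,z_j$ meet exactly when $j=\sigma i$ for some $\sigma\in I$. In that case let $t$ be a parameter at $y_i$. Then $t(z_i)$ has order $|I_i|$. Since $\sigma\notin I_i$, it multiplies the leading term of $t(z_i)$ by a root of unity different from $1$. Thus $t(z_i)-t(z_j)$ has order $|I_i|$, which proves (3).

*Case 2: $\Gamma_0$ is a cone with vertex $o$.* Then $\Gamma_0$ is not a branch component, so by (1) it suffices to show $\operatorname{ord}_\Gamma A_i\le0$. The map $Z\dashrightarrow\mathbb P^{n-1}$ is smooth over the generic point of $\Gamma_0$. Base change gives a smooth $O$-model $\mathcal U$ of an open subset of $C_\Omega\setminus\Xi$, which contains the section $z_i$ and on which $d\varphi/\varphi$ generates $\omega_{\mathcal U/O}$.

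Let $\mathcal C_0$ be the closed fibre of $\mathcal C_O$. The pair $(\mathcal C_O,\Xi+\mathcal C_0)$ is log canonical. Hence every section of $\omega_{\mathcal C_O/O}(\Xi)^{\otimes r}$ is a regular section of $\omega_{\mathcal U/O}^{\otimes r}$. For large $r$ these sections generate $\psi_i^{\otimes r}$ over $O$. It follows that $\psi_i\subset O\cdot d\varphi/\varphi$ at $\Gamma$, that is, $\operatorname{ord}_\Gamma A_i\le0$. ∎

From now on, divide intersection numbers on $X$ by $\deg p_i$. Put $L_i=p_i^*L$ and $M=q^*\gamma$, so that
$$L_1+\dots+L_k\equiv\nu M.\tag{3.1}$$
By admissibility, negligible divisors have zero intersection with $M^{n-1}$. By (3.1) they also have zero intersection with each $L_i^{n-1}$. Since $K_W\cdot L^{n-1}=0$, property (4) gives
$$A_i\cdot L_i^{n-1}=(n+1)H\cdot\alpha,\qquad \sum_iR_i\cdot L_1^{n-1}=B\cdot\alpha.\tag{3.2}$$

## 4. Surfaces: proof of Theorem 2.1(a)

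Here $\alpha=\nu\gamma$ and $M^2=k\gamma^2$. We may assume $\Lambda\ge15k$, so in particular $\nu\ge2k$. Let $H$ be the moving part of $|K_Y+5\gamma|$. By Lemma 2.2, $K_Y\cdot\gamma\le0$, and so $H\cdot\gamma\le5\gamma^2$. Put
$$\ell_i=\frac{L_i}{L_i\cdot M},\qquad w_{ij}=\delta_{ij}\cdot M,\qquad w=\sum_{j\neq i}w_{ij}=B\cdot\gamma.$$
Lemma 2.2 gives $w\ge\Lambda\gamma^2\ge15M^2$. By property (4) and (3.2),
$$A_i\cdot M\le w+15M^2\le2w,\qquad A_i\cdot\ell_i\le15,\qquad (A_i-3H)\cdot L_i=0.$$
The last equality implies $(A_i-3H)^2\le0$. Using (1.1), we get
$$A_i^2\le6A_i\cdot H\le12\,\frac{(A_i\cdot M)(H\cdot M)}{M^2}\le120\,w.$$
The key point is that this bound is linear in $w$.

The class $\delta_{ij}-w_{ij}\ell_i$ lies in the Euclidean space $M^\perp$. By properties (1) and (2),
$$\sum_{j\ne i}|\delta_{ij}-w_{ij}\ell_i|^2\le\sum_{j\ne i}\big(\delta_{ij}\cdot A_i+2w\,\delta_{ij}\cdot\ell_i\big)\le A_i^2+2w\,A_i\cdot\ell_i\le150\,w.$$
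We also have
$$w_{ij}^2|\ell_i-\ell_j|^2\le2|\delta_{ij}-w_{ij}\ell_i|^2+2|\delta_{ij}-w_{ij}\ell_j|^2.$$
Summing over $i,j$ and using transitivity gives $\sum_jw_{1j}^2|\ell_1-\ell_j|^2\le600w$.

By (3.1), the mean of the $\ell_i$ is $M/M^2$. Since $L_i\cdot M\ge L^2$ by Lemma 2.2,
$$\ell_i^2\le\frac1{L_i\cdot M}=\frac k{\nu M^2}\le\frac1{2M^2},\qquad\text{so}\qquad\Big|\ell_i-\frac M{M^2}\Big|^2\ge\frac1{2M^2}.$$
Rescale the vectors $\ell_i-M/M^2$ to unit vectors $v_i$. They sum to zero, $G$ permutes them by isometries, and
$$\mathcal D:=\sum_{j\neq1}w_{1j}^2|v_1-v_j|^2\le1200\,k\,w\,\gamma^2.\tag{4.1}$$
Since $w\ge\Lambda\gamma^2$, Theorem 2.1(a) follows from (4.1) and the next lemma.

**Lemma 4.1.** We have $w^2\le3k^2\mathcal D$, and $w^2\le C_2k\mathcal D$ for an absolute constant $C_2$.

*Proof.* Let $\rho_1\le\dots\le\rho_{k-1}$ be the distances from $v_1$ to the other $v_j$. Join $i\ne j$ when $|v_i-v_j|\le\rho_r$. This graph is connected by primitivity, and has valency at least $r$. Let $D_r$ be its diameter.

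Since $\sum v_i=0$, some $|v_1-v_j|$ is at least $\sqrt2$. Thus $D_r\rho_r\ge\sqrt2$. By Cauchy–Schwarz,
$$w^2\le\mathcal D\sum_r\rho_r^{-2}\le\frac{\mathcal D}2\sum_rD_r^2.\tag{4.2}$$
The closed neighbourhoods of every third vertex of a geodesic are disjoint, so $D_r\le3k/(r+1)$. As $\frac92(\frac{\pi^2}6-1)<3$, the first inequality follows.

For the second we use the following case of [TT, Corollary 2.5].

> There are absolute constants $n_0\ge2$ and $C_3$ with this property. Let a group act faithfully and transitively on a connected graph with $k$ vertices, valency $r'$ and diameter $D\ge\max\{n_0,(k/(r'+1))^{1/3}\}$. Then it has a normal subgroup whose orbits have diameter at most $D^{3/4}$, such that the quotient group has an abelian subgroup of index at most $C_3$.

Let $\bar G$ be the image of $G$ in $S_k$. If $D_r\le n_0(k/r)^{1/3}$ for all $r$, then (4.2) gives $w^2\le\frac32n_0^2k\mathcal D$.

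Otherwise the quoted result applies to $\bar G$. The normal subgroup it provides is intransitive, hence trivial. So $\bar G$ has an abelian subgroup of index at most $C_3$, and its irreducible complex representations have dimension at most $C_3$.

Consider the Laplacian $(\Delta x)_i=\sum_jw_{ij}(x_i-x_j)$ on $\mathbb C^k$. By property (3),
$$\Delta=\sum_\Gamma(\Gamma\cdot M)\sum_{\sigma\in I_\Gamma}(1-\sigma)=\sum_\Gamma b_\Gamma P_\Gamma.$$
Here $\Gamma$ runs over the curves whose inertia group $I_\Gamma$ moves some sheet, $b_\Gamma=|I_\Gamma|\,\Gamma\cdot M$, and $P_\Gamma$ is the orthogonal projection onto the complement of the $I_\Gamma$-invariants. In particular $\Delta$ comes from the centre of the group algebra, and $w=\Delta_{11}\le\sum b_\Gamma$.

A nontrivial irreducible constituent of $\mathbb C^k$ is faithful for $\bar G$, since a nontrivial kernel would be transitive. Each $P_\Gamma$ therefore has trace at least $1$ on it. Hence $\Delta$ acts on it by a scalar at least $w/C_3$. Applying this to the coordinates of the $v_i$ gives
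$$\sum_jw_{1j}|v_1-v_j|^2\ge2w/C_3.$$
Since $\sum_j|v_1-v_j|^2=2k$, Cauchy–Schwarz gives $(2w/C_3)^2\le2k\mathcal D$. ∎

## 5. Arbitrary dimension: proof of Theorem 2.1(b)

We first choose $H$ more carefully.

**Lemma 5.1.** After blowing up $Y$, there is an admissible $H$ with
$$H\cdot\alpha\le\kappa\,\gamma\cdot\alpha,\qquad (K_Y+(n+2)H)\cdot H^{n-1}\le\kappa H^n,$$
where $\kappa$ depends only on $n$.

*Proof.* Put $N=K_Y+m\gamma$. Blow up so that the moving parts $H_0$ of $|N|$ and $H_1$ of $|K_Y+(n+2)N|$ are free. The second system is nonempty, because $K_Y+(n+1)H_0$ is the class of a ramification divisor.

Put $H=H_0+H_1$. It is admissible because $H_0$ is. Since $K_Y\preceq N$, we have $H\preceq(n+4)N$. Lemma 2.2 then gives the first inequality.

We claim that
$$\operatorname{vol}(N)\le n!\;h^0(K_Y+N+(n+1)H_0).\tag{5.1}$$
Choose sections $s_0,\dots,s_n$ of $H_0$ with the $u_i=s_i/s_0$ algebraically independent, and take $H_0=\operatorname{div}s_0$. Spread out and reduce to a general geometric fibre of large characteristic $p$. The right side of (5.1) is unchanged, $h^0(pN)$ does not decrease, and $du_1\wedge\dots\wedge du_n\ne0$.

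For $t\in H^0(pN)$ and $a\in\{0,\dots,p-1\}^n$, the form $t\,u^a\,du_1\wedge\dots\wedge du_n$ has poles bounded by $p(N+(n+1)H_0)$. The Cartier operator sends it to $H^0(K_Y+N+(n+1)H_0)$. If all $p^n$ images vanish then $t=0$, because the $u^a$ form a basis of the function field over its $p$-th powers. Thus
$$h^0(pN)\le p^n\,h^0(K_Y+N+(n+1)H_0).$$
Letting $p\to\infty$ proves (5.1).

If $|D|$ defines a generically finite map, the degree bound for nondegenerate varieties gives $h^0(D)\le\operatorname{vol}(D)+n$. So (5.1) yields
$$\operatorname{vol}(N)\le n!\,h^0(H)\le(n+1)!\,H^n.$$

Finally put $D=K_Y+(n+2)H$, whose linear system contains $|H|$. By Kawamata–Viehweg vanishing, $H^0(D)$ surjects onto the sections of $D$ on a general complete intersection curve of class $H^{n-1}$. Riemann–Roch on that curve gives
$$D\cdot H^{n-1}\le2h^0(D)\le2\operatorname{vol}(D)+2n.$$
Since $D\preceq(1+(n+2)(n+4))N$, the second inequality follows. ∎

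Apply Proposition 3.1 to this $H$, and put $E_i=A_i+H$. These classes are nef and big. In this section $C$ denotes varying constants depending only on $n$, and $x\ll y$ means $x\le k^Cy$.

**Step 1. There is a connected graph on $\{1,\dots,k\}$ such that $E_j\preceq k^CE_i$ whenever $i,j$ are adjacent.**

The number $E_i\cdot H^{n-1}$ is independent of $i$. If it is at most $2\kappa H^n$, then (1.2) gives $E_j\preceq2n\kappa H\preceq2n\kappa E_i$ for all $i,j$.

Otherwise, property (4) and Lemma 5.1 give $R_i\cdot H^{n-1}\ge\frac12E_i\cdot H^{n-1}$. Join $i,j$ when
$$\delta_{ij}\cdot H^{n-1}\ge\frac1{2k}E_i\cdot H^{n-1}.$$
This invariant graph has an edge, so it is connected. Fix an edge and write $\delta=\delta_{ij}$. Put $s_a=E_i^aH^{n-a}$, and for $0\le a\le n-1$ put
$$\theta_a=\frac{\delta\cdot E_i^aH^{n-1-a}}{s_{a+1}},\qquad\beta_a=\frac{E_j\cdot E_i^aH^{n-1-a}}{s_{a+1}}.$$
Then $0\le\theta_a\le1$, $\ \theta_0\ge1/(2k)$ and $\beta_0=1$.

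For $a\le n-2$, set $Q(x,y)=x\cdot y\cdot E_i^aH^{n-2-a}/s_{a+2}$ and $H'=(s_{a+2}/s_{a+1})H$. By definition,
$$Q(E_i,E_i)=Q(E_i,H')=1,\quad Q(\delta,H')=\theta_a,\quad Q(E_j,H')=\beta_a,\quad Q(E_i,E_j)=\beta_{a+1}.$$
By property (2),
$$Q(\delta,E_i)=Q(\delta,E_j)=\theta_{a+1},\qquad Q(\delta,\delta)\ge-\theta_{a+1}.$$
The Hodge index inequality for $\delta+\theta_aH'$ and $E_i$ gives
$$2\theta_a^2-\theta_{a+1}\le(\theta_a+\theta_{a+1})^2,\qquad\text{so}\qquad\theta_{a+1}\ge\theta_a^2/4.$$
The class $x=\delta+H'/\theta_a$ has $Q(x,x)\ge1$, so (1.1) gives
$$\beta_{a+1}\le2\,(1+1/\theta_a)(1+\beta_a/\theta_a).$$
By induction $\beta_{n-1}\ll1$. Now apply (1.2).

**Step 2. The average $P=\frac1k\sum E_i$ satisfies $P\preceq k^CE_1$.**

In this step, rescale intersection numbers so that $P^n=1$. The numbers $t_a=E_i^aP^{n-a}$ are independent of $i$. They are log-concave and $t_0=t_1=1$, so $t_a\le1$. By (1.2) it suffices to prove $t_n\gg1$. For this it suffices to show, for $1\le a\le n-1$, that
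$$\eta:=\sqrt{t_{a+1}}\,/\,t_a\gg1.$$

For a monomial $\mu$ of degree $a$ in the $E_i$, put
$$\lambda_l(\mu)=\frac{\mu\cdot E_l\cdot P^{n-a-1}}{\mu\cdot P^{n-a}}.$$
Let $i,j$ be adjacent, and let $\mu'$ be a monomial of degree $a-1$ in $E_i,E_j$. Set
$$Q(x,y)=x\cdot y\cdot\mu'\cdot P^{n-a-1},\qquad u=\frac{E_i}{Q(E_i,P)},\qquad u'=\frac{E_j}{Q(E_j,P)}.$$
By Step 1, $Q(E_i,E_j)\ll t_{a+1}$, while $Q(E_i,P)$ and $Q(E_j,P)$ are $\gg t_a$. Thus $u-u'\in P^\perp$ satisfies
$$|u-u'|^2\le2Q(u,u')\ll\eta^2.$$
Since $E_l\preceq kP$ for every $l$, (1.1) gives $|E_l^\perp|^2\le k^2Q(P,P)\ll1$. Therefore
$$|\lambda_l(\mu'E_i)-\lambda_l(\mu'E_j)|=|Q(u-u',E_l)|\ll\eta.$$

Follow a path from $1$ to $l$, changing one factor at a time. This takes at most $ak$ steps. Since $\lambda_l(E_l^a)=t_{a+1}/t_a\le\eta$, we get $\lambda_l(E_1^a)\ll\eta$. The average of $\lambda_l(E_1^a)$ over $l$ is $1$, so $\eta\gg1$.

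**Step 3. Conclusion.** Combining Lemma 2.2, (3.2), Step 2 and Lemma 5.1 gives
$$\Lambda\,\gamma\cdot\alpha\le B\cdot\alpha=\sum_iR_i\cdot L_1^{n-1}\le kP\cdot L_1^{n-1}\ll E_1\cdot L_1^{n-1}=(n+2)H\cdot\alpha\ll\gamma\cdot\alpha.$$
This proves Theorem 2.1(b). ∎

## 6. Proofs of the main theorems

We need two observations to verify (H2) and (H3).

**Multiplicities.** If an effective divisor $D$ on a smooth variety has multiplicity at most $\mu$ at every point, then
$$\operatorname{ord}_ED\le\mu\,a_E\tag{6.1}$$
for all exceptional $E$. This is the standard fact that a pair with multiplicities at most one is canonical [KSC, Exercise 6.18].

**Divisibility.** Let $(U,L)$ be a polarized K3 surface or abelian variety of dimension $n$. Let $T\subset H^2(U,\mathbb Z)$ be the kernel of $x\mapsto x\cdot L^{n-1}$. Then $H^2(U,\mathbb Z)/T\cong\mathbb Z$. Write $L=\nu_0\xi$ modulo $T$, where $\xi$ is a generator and $\nu_0>0$.

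Suppose a generically finite dominant map $\Phi:U\dashrightarrow Y$ satisfies $\Phi_*T=0$ in rational cohomology. Then $\Phi_*L=\nu_0\Phi_*\xi$. By the Lefschetz $(1,1)$ theorem, the integral class $\Phi_*\xi$ is the class of a divisor. Hence
$$\Phi_*L\equiv\nu_0\gamma\quad\text{with $\gamma$ integral.}\tag{6.2}$$

### Primitive maps from surfaces, and Theorem C

Let $V$ be a K3 or abelian surface with $NS(V)=\mathbb ZL$. Let $V\dashrightarrow Y$ be primitive of degree $k$, with $p_g(Y)=0$. Condition (H1) is clear.

The Hodge structure $T_{\mathbb Q}$ is irreducible and has nonzero $(2,0)$-part, so its pushforward to $Y$ vanishes. Since $H^2(V,\mathbb Z)$ is unimodular, $\nu_0=L^2$. Thus (H3) holds with $\nu=L^2$.

Consider a linear system of class $bL$ without fixed components. A general member is smooth away from the base points. Intersecting two general members shows that its multiplicity at a base point is at most $b\sqrt{L^2}$. By (6.1), (H2) holds with $\tau=\sqrt{L^2}$.

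Hence $\Lambda\ge\sqrt{L^2}-k$, and Theorem 2.1(a) gives
$$L^2\le(16k)^6,\qquad L^2\le(C_1+1)^2k^4.\tag{6.3}$$
This proves Theorem C. ∎

### Proof of Theorem A

Let $S\dashrightarrow Y_0$ be dominant, with $p_g(Y_0)=0$. Choose a minimal intermediate field $\mathbb C(S')$ with $p_g(S')>0$, and a maximal proper subfield $\mathbb C(Y)$ of it containing $\mathbb C(Y_0)$. Then $S'\dashrightarrow Y$ is primitive, say of degree $k$, and $p_g(Y)=0$. Let $e$ be the degree of $\rho:S\dashrightarrow S'$.

The surface $S'$ has irregularity zero, Kodaira dimension at most zero, and $p_g>0$. We may therefore take it to be a K3 surface. Its transcendental lattice $T'$ pulls back into $T$, and $T_{\mathbb Q}$ is irreducible. So $T'$ has rank $21$, and $\operatorname{Pic}(S')=\mathbb ZL'$.

The maps $\rho^*:T'\to T$ and $\rho_*:T\to T'$ are integral and adjoint, and both composites are multiplication by $e$. If $x\in T^\vee$, then $\rho_*x\in T'^\vee$, so $(L'^2)\rho_*x\in T'$. Applying $\rho^*$ gives $e(L'^2)x\in T$. As $T^\vee/T$ is cyclic of order $L^2$, we conclude that $L^2$ divides $eL'^2$.

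Applying (6.3) to $S'$ now gives
$$L^2\le(16ek)^6,\qquad L^2\le(C_1+1)^2(ek)^4.$$
Since $ek$ is at most the degree of $S\dashrightarrow Y_0$, the theorem follows. ∎

### Proof of Theorem B

For very general $(A,L)$, the Hodge group is $\mathrm{Sp}_{2g}$. Hence $NS(A)=\mathbb ZL$, and $T_{\mathbb Q}$ is an irreducible Hodge structure containing $H^{2,0}(A)$. In a symplectic basis one sees that $x\cdot L^{g-1}$ ranges over $(g-1)!\,d_2\cdots d_{g-1}\mathbb Z$, while $L^g=g!\,d_2\cdots d_g$. Therefore $\nu_0=g\,d_g$.

Call a subfield $\mathbb C(Y)\subset\mathbb C(A)$ of finite index *large* if all holomorphic $2$-forms on $A$ descend to $Y$. If it is not large, then $h^{2,0}(Y)<h^{2,0}(A)$, so the pushforward kills $T$ by irreducibility.

If it is large, every local deck transformation $\phi$ satisfies $\bigwedge^2d\phi=\mathrm{id}$. Since $g\ge3$, this forces $d\phi=\pm\mathrm{id}$. Thus $\phi$ extends to a map $x\mapsto\pm x+b$, and $A\dashrightarrow Y$ is birationally the quotient by a finite group of such maps.

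It remains to bound the degree of a map $A\dashrightarrow Y_0$ for which $\mathbb C(Y_0)$ is not large, as is the case for $Y_0=\mathbb P^g$. Choose a minimal large intermediate field $\mathbb C(V)$, where $V=A/J$ and $|J|=e$. Choose a maximal proper subfield $\mathbb C(Y)$ of it containing $\mathbb C(Y_0)$. Then $V\dashrightarrow Y$ is primitive, say of degree $k$, and $\mathbb C(Y)$ is not large.

The stabilizers of $J$ have order at most $2$, and only finitely many points have a nontrivial one. So $V$ is $\mathbb Q$-factorial with $K_V\equiv0$, and $L$ descends to a rational class satisfying (H1). By (6.2), (H3) holds with $\nu=g\,d_g/e$.

For (H2) we use Bauer's theorem [Ba, Theorem 1(b)]: the Seshadri constant $\varepsilon$ of a very general $(A,L)$ is at least $\frac14(2L^g)^{1/g}$. Intersecting on the blow-up of a point shows that an effective divisor of class $bL$ on $A$ has multiplicities at most
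$$bL^g/\varepsilon^{g-1}\le b\tau_0,\qquad\text{where }\tau_0=4^{g-1}(L^g)^{1/g}.$$

Let $E$ be exceptional over $V$. Let $E'$ be a divisor over $A$ lying above it, with ramification index $r\in\{1,2\}$. Then $a_{E'}+1=r(a_E+1)$. If $r=2$, the centre of $E'$ is a point, so $a_{E'}\ge g-1\ge2$. In both cases $ra_E\ge a_{E'}/2$. Since $\operatorname{ord}_{E'}=r\operatorname{ord}_E$ on $\mathbb C(V)$, (6.1) gives (H2) with $\tau=2\tau_0$.

Theorem 2.1(b), together with $L^g\le g!\,d_g^{\,g-1}$, now gives
$$\frac{g\,d_g}{e}-k\le2\cdot4^{g-1}(g!)^{1/g}\,d_g^{\,1-1/g}\,k^{C(g)}.$$
Taking $C(g)\ge1$, we obtain $d_g^{1/g}\le C'(g)\,(ek)^{C(g)}$. Since $ek$ is at most the degree of $A\dashrightarrow Y_0$, the theorem follows. ∎

## References

[ACG] E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of Algebraic Curves II*, Springer, 2011.

[Ba] Th. Bauer, Seshadri constants and periods of polarized abelian varieties, *Math. Ann.* 312 (1998), 607–623.

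[BCCD] D. Bejleri, N. Chen, B. Church, K. DeVleming, Irrationality and Noether–Lefschetz loci in the moduli space of K3 surfaces, arXiv:2611.14294.

[BDELU] F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery, Measures of irrationality for hypersurfaces of large degree, *Compos. Math.* 153 (2017), 2368–2393.

[Ch] N. Chen, Degree of irrationality of very general abelian surfaces, *Algebra Number Theory* 13 (2019).

[CM] N. Chen, O. Martin, A primer on measures of irrationality, arXiv:2509.03783.

[CMNP] E. Colombo, O. Martin, J. C. Naranjo, G. P. Pirola, Degree of irrationality of a very general abelian variety, arXiv:1906.11309.

[EL] L. Ein, R. Lazarsfeld, The Konno invariant of some algebraic varieties, *Eur. J. Math.* 6 (2020).

[HJY] S. Huang, Z. Jiang, X. Yang, Degree of irrationality of abelian surfaces, arXiv:2609.02169.

[Kn] F. Knudsen, The projectivity of the moduli space of stable curves II, *Math. Scand.* 52 (1983).

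[Ko] J. Kollár, Singularities of pairs, *Proc. Sympos. Pure Math.* 62, Part 1 (1997).

[KSC] J. Kollár, K. Smith, A. Corti, *Rational and Nearly Rational Varieties*, Cambridge University Press, 2004.

[Ku] Vik. S. Kulikov, On Chisini's conjecture, *Izv. Math.* 63 (1999).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[Ma] O. Martin, The degree of irrationality of most abelian surfaces is 4, arXiv:1911.00296.

[Mo] F. Moretti, The polarized degree of irrationality of K3 surfaces, arXiv:2303.07289.

[St] D. Stapleton, *The degree of irrationality of very general hypersurfaces in some homogeneous spaces*, Ph.D. thesis, Stony Brook University, 2017.

[TT] R. Tessera, M. Tointon, A finitary structure theorem for vertex-transitive graphs of polynomial growth, arXiv:1908.06044.
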